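\documentclass[reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\one}{\mathbf 1}
\newcommand{\sS}{\mathsf S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\begin{document}

\title[Deterministic exponential mixing]{Deterministic exponential mixing on the sphere\\ and other surfaces with smooth flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

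\begin{abstract}
On every compact connected oriented surface, with or without boundary, we construct a deterministic incompressible velocity field that mixes every mean-free Sobolev datum exponentially fast and has all its derivatives bounded uniformly in time. The field is time-periodic except for $O(\log t)$ switches before time $t$: six copies of one periodic flow are run cyclically, for geometrically increasing durations. With diffusivity $\kappa$, the same field dissipates all bounded data on the optimal time scale $|\log\kappa|$. Each of the periodic flows has unmixed islands, and we place them so that their effects cancel exactly after four stages.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact connected oriented Riemannian surface with smooth, possibly empty, boundary. We normalize its area by $|M|=1$. The main examples are the sphere, the torus and smooth bounded planar domains. We call a velocity field \emph{admissible} if it is smooth, divergence-free and tangent to $\partial M$. A passive scalar carried by such a field $u$ solves
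\begin{equation}\label{eq:AD}
\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho,\qquad \rho(0)=\rho_0,
\end{equation}
with Neumann boundary conditions if $\kappa>0$. For $\kappa=0$ we have $\rho(t)=\rho_0\circ\phi_t^{-1}$, where $\phi_t$ is the flow of $u$. Mixing is measured in the norm of $H^{-s}$, the dual of $H^s(M)$. The field $u$ is a \emph{universal exponential mixer} if $\|\rho(t)\|_{H^{-s}}$ decays exponentially for every mean-free $\rho_0\in H^s$.

Del Zotto and Nualart \cite{DZN} obtained smooth universal exponential mixers on $\Sph$ by alternating two Rossby--Haurwitz flows. As in the earlier example on the torus \cite{BCZG}, new random parameters are drawn at every step, and the proof rests on their independence. They point to deterministic alternation of smooth flows as an open problem. In this paper we show that smooth flows can mix exponentially with no randomness at all, and with a time dependence that departs from periodicity only logarithmically often.

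\subsection{Construction of the vector field}
In Section~\ref{sec:blocks} we build three sets $H_1,H_2,H_3\subset M$, each a finite union of closed discs of total area $\eps$, such that
\begin{equation}\label{eq:holes}
H_1\cap H_2=\emptyset,\qquad |H_2\cap H_3|=\eps^2,\qquad H_3\cap H_1=\emptyset .
\end{equation}
We call them \emph{holes}, write $\Omega_i=\operatorname{int}M\setminus H_i$, and read all indices modulo $3$. We also build admissible fields $v_i,w_i$ which are $1$-periodic in time and vanish near integer times. Their time-one maps $F_i,G_i$ preserve $\Omega_i$ and mix it exponentially, while $G_i=F_i^{-1}$ on $H_i$.

Given an integer $K\ge2$, set $t_0=0$ and $t_k=2(K+\dots+K^k)$, and define
\begin{equation}\label{eq:u}
u(t)=\begin{cases}v_k(t),& t_{k-1}\le t<t_{k-1}+K^k,\\ w_k(t),& t_{k-1}+K^k\le t<t_k,\end{cases}\qquad k=1,2,\dots
\end{equation}
Every space-time derivative of $u$ is bounded on $[0,\infty)\times M$. We refer to $[t_{k-1},t_k]$ as the $k$-th \emph{stage}.

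The mechanism is the following. At large scales, a long stage acts like the projection $E_i$ that replaces a function by its mean on $\Omega_i$ and leaves it unchanged on $H_i$. Conditions \eqref{eq:holes} give
\begin{equation}\label{eq:nil}
E_1E_3E_2E_1f=0\qquad\text{whenever }\int_Mf=0 .
\end{equation}
Indeed, $E_2E_1f$ is constant on $H_2$ and on $\Omega_2$. Its mean over $\Omega_3$ is zero, because $H_2$ and $H_3$ are independent. Hence $E_3E_2E_1f$ vanishes on $H_1$, and is annihilated by $E_1$. So four stages of length comparable to $t$ leave only an error that is exponentially small in $t$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There exist $1$-periodic admissible fields $v_i,w_i$, $i=1,2,3$, and a number $K_0$ with the following property. Let $K\ge K_0$ be an integer and let $\phi_t$ be the flow of \eqref{eq:u}. For every $s>0$ there are $C_s,\lambda_s>0$ such that
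\begin{equation}\label{eq:main}
\left|\int_M f\,(\psi\circ\phi_t)\right|\le C_se^{-\lambda_st}\|f\|_{H^s}\|\psi\|_{H^s}
\end{equation}
for all $t\ge0$ and all $f,\psi\in H^s(M)$ with $\int_Mf=0$.

The six fields are push-forwards of a single one by area-preserving diffeomorphisms. On the round sphere, the three pairs $(v_i,w_i)$ can be taken to be rotated copies of one pair.
\end{theorem}

By duality, $u$ is a universal exponential mixer.

\begin{corollary}
For $\kappa=0$ and every mean-free $\rho_0\in H^s(M)$, the solution of \eqref{eq:AD} satisfies
\[
\|\rho(t)\|_{H^{-s}}\le C_se^{-\lambda_st}\|\rho_0\|_{H^s}\qquad\text{for all }t\ge0 .
\]
\end{corollary}

The same field, which does not depend on $\kappa$, dissipates in logarithmic time.

\begin{theorem}\label{thm:diss}
Let $u$ be as in Theorem~\ref{thm:main} and let $2<p\le\infty$. There are $C,c>0$ such that, for all $\kappa\in(0,\frac12)$ and all mean-free $\rho_0\in L^p(M)$,
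\[
\|\rho(t)\|_{L^2}\le C\kappa^c\|\rho_0\|_{L^p}\qquad\text{for all }t\ge C|\log\kappa| .
\]
\end{theorem}

\begin{remark}
We comment on the sharpness and the limits of these statements.
\begin{enumerate}[label=(\roman*)]
\item For uniformly Lipschitz fields, mixing is at most exponential \cite{CDL}. Also, a fixed $H^1$ datum loses almost no energy before time $c|\log\kappa|$, by the argument for \eqref{eq:basic} below. Both time scales are therefore optimal.

\item We do \emph{not} construct a smooth time-periodic exponential mixer. To our knowledge that problem remains open on the sphere and on the torus. However, the number of switches cannot be reduced to $o(\log t)$ without solving it along a sequence of times. Suppose that finitely many smooth periodic fields, switched at integer times $s_1<s_2<\cdots$ with $o(\log t)$ switches before time $t$, satisfy \eqref{eq:main} for $s=1$. If the switches stop, the last field is an exponential mixer. Otherwise $s_{j+1}/s_j\to\infty$ along a subsequence on which the same time-one map $X$ is used. Applying \eqref{eq:main} to $f\circ\phi_{s_j}$ gives, with $m=s_{j+1}-s_j$ and $j$ large,
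\[
\left|\int_Mf\,(\psi\circ X^m)\right|\le Ce^{Cs_j-\lambda_1s_{j+1}}\|f\|_{H^1}\|\psi\|_{H^1}\le e^{-\lambda_1m/2}\|f\|_{H^1}\|\psi\|_{H^1}.
\]

\item Our estimates start from time $0$ and are not uniform in the starting time. Unlike \cite{DZN,CIS}, we do not obtain a $\kappa$-independent exponential rate for all later times, nor the case $p=2$ of Theorem~\ref{thm:diss}.

\item The proofs use the fields only through their time-one maps. On $\Sph$ every area- and orientation-preserving diffeomorphism is a finite product of time-one maps of steady flows, because the group is simple \cite{Ba2}. So on $\Sph$ the field can be chosen to be a deterministic alternation of finitely many steady flows, smoothly reparametrized in time.
\end{enumerate}
\end{remark}

\subsection{Context and contributions}
Exponential mixers adapted to a given datum were built in \cite{YZ,ACM}, and the first universal one in \cite{EZ}. The latter is time-periodic but not Lipschitz. Time-periodic Lipschitz examples on the torus, made of piecewise linear shears, appear in \cite{MSW,ELM}. Spatially smooth two-dimensional examples have been obtained from random dynamics \cite{BBPS,BCZG,Co,CIS,DD,DZN}; see the survey \cite{CCIM}. In dimension three, Jiang and Zhang \cite{JZ} recently found a smooth steady exponential mixer on $\mathbb T^3$. On surfaces, Katok \cite{Ka} constructed smooth Bernoulli diffeomorphisms, and polynomial rates are known for $C^{1+\beta}$ versions of them \cite{PSS}.

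Our basic map is a pseudo-Anosov map whose singular points are opened into discs. This device is not new: it goes back to Przytycki \cite{Pr}, and we use it in the form of the area-preserving blow-up of Berger and Turaev \cite{BT}. Pseudo-Anosov maps were introduced into stirring by Boyland, Aref and Stremler \cite{BAS}. Exponential mixing is carried through a singular change of coordinates, by a cutoff like ours, in \cite{JZ}. We also use standard tools of hyperbolic dynamics: averages along curves, Margulis' thickening argument and Hopf's argument. The new points are the following.
\begin{enumerate}[label=(\roman*)]
\item The islands are kept, and are cancelled by the exact identity \eqref{eq:nil}. A mere contraction in \eqref{eq:nil} would give only polynomial decay, since there are only $O(\log t)$ stages.
\item Each switch creates tangencies between the old unstable and the new stable foliation, and these may unmix the scalar. Only boundedly many switches matter at any given time, so it is enough that finitely many fixed functions vanish to finite order.
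\item A smooth map that is hyperbolic up to the edge of a hole cannot be the identity inside it. The shear in the holes would produce a different foliation at every stage. We undo it exactly with the second map $G_i$, which keeps mixing outside the holes.
\end{enumerate}

\subsection*{Organization of the paper}
Section~\ref{sec:blocks} constructs the six maps. Section~\ref{sec:curves} studies averages along curves and their behaviour under a switch. Theorem~\ref{thm:main} is proved in Section~\ref{sec:mix}, and Theorem~\ref{thm:diss} in Section~\ref{sec:diss}.

The constants $C,c>0$ may change from line to line. We write $\|f\|_\Lip=\|f\|_\infty+\|\nabla f\|_\infty$, and $\av{f}{\Omega}$ for the mean of $f$ over $\Omega$.

\section{The building blocks}\label{sec:blocks}

We say that a smooth function has \emph{finite order} on a compact set if at each of its points some derivative, possibly of order zero, is nonzero. By the one-dimensional sublevel set estimate and Fubini's theorem, such a function $\tau$ satisfies
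\begin{equation}\label{eq:sublevel}
|\{|\tau|\le\delta\}|\le C\delta^c
\end{equation}
on that set.

\subsection{Pseudo-Anosov maps}
Let $\widehat M$ be the closed surface obtained by collapsing each component of $\partial M$ to a point. We collect the classical facts that we need.

\begin{proposition}\label{prop:pA}
There are a finite set $\Sigma\subset\widehat M$, consisting of the collapsed boundary components and at least three other points, a number $\Lambda>1$, and a homeomorphism $A$ of $\widehat M$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\widehat M\setminus\Sigma$ has an atlas of \emph{flat charts} $(x,y)$ with transition maps $\pm(x,y)+\mathrm{const}$. Each point of $\Sigma$ is a cone point of angle $p\pi$ for some integer $p\ge1$.
\item In flat charts $A(x,y)=\pm(\Lambda x,\Lambda^{-1}y)+\mathrm{const}$. The map $A$ fixes each point of $\Sigma$ and each horizontal or vertical ray issuing from it.
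\item $A$ is isotopic to the identity relative to the collapsed boundary components.
\item If the flat area is normalized to one and $f,g$ are Lipschitz for the flat metric, then
\[
\left|\int g\,(f\circ A^n)-\int f\int g\right|\le Ce^{-c|n|}\|f\|_{\Lip}\|g\|_{\Lip},\qquad n\in\mathbb Z.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Puncture $\widehat M$ at the collapsed components and at three further points, and push one more point around a loop that fills the punctured surface. By Kra's theorem \cite{Kr} (see \cite[Chapter 14]{FM}), the resulting mapping class is pseudo-Anosov. It is trivial once the pushed point is forgotten. Let $\Sigma$ consist of the marked points and the singularities of its pseudo-Anosov representative. A power of this representative satisfies (a)--(c).

By \cite[Expos\'e 10]{FLP}, $A$ has a Markov partition by flat rectangles, which codes the area as a mixing finite Markov chain. Cylinders over the times $[-j,j]$ have diameter $O(\Lambda^{-j})$. Approximating $f$ and $g$ by functions constant on such cylinders, with $j=\lfloor |n|/4\rfloor$, gives (d). See \cite{FGL} for much finer results.
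\end{proof}

\subsection{Opening the singularities}
Fix a small $\eps>0$ and scale the flat structure to have area $1-\eps$. At a point of $\Sigma$ with cone angle $p\pi$, write $x=r\cos\vartheta$ and $y=r\sin\vartheta$, and put
\[
I=\frac{pr^2}{4},\qquad \theta=\frac{2\vartheta}{p}\in\mathbb R/2\pi\mathbb Z .
\]
Then $dx\wedge dy=dI\wedge d\theta$. Near this point $A$ is the time-$\log\Lambda$ map of the Hamiltonian
\[
h=xy=\frac2p\,I\sin p\theta .
\]
Replace the point by the circle $\{I=0\}$. If it does not come from $\partial M$, fill the circle with a Euclidean disc of some radius $b$. We use polar coordinates $(\varrho,\theta)$ on the disc and set $I=(\varrho^2-b^2)/2$, so that $(I,\theta)$ is a chart across the circle. Extend $h$ to the disc by
\[
h=g(\varrho)\sin p\theta .
\]
Here $g$ is smooth, equals $2I/p$ near $b$ and $-\varrho^p$ near $0$, and is negative on $(0,b)$ with a single, nondegenerate, critical point there.

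Choose the radii so that the union $H$ of the discs $D_1,D_2,\dots$ has area $\eps$, with $|D_1|=\eps^2<|D_2|$. We obtain a smooth surface of area one, diffeomorphic to $M$. By Moser's theorem \cite{Mo,Ba1}, we may identify it with $M$ by an area-preserving diffeomorphism.

Let $F$ be equal to $A$ on $\Omega=\operatorname{int}M\setminus H=\widehat M\setminus\Sigma$, and to the time-$\log\Lambda$ map of $h$ on $H$ and $\partial M$. Near each circle $F$ is the flow of a smooth Hamiltonian, so $F$ is a smooth area-preserving diffeomorphism. By (c) it is homotopic, hence smoothly isotopic, to the identity \cite[Section 1.4]{FM}. By Moser's argument the isotopy can be taken area-preserving. Thus $F$ is the time-one map of a $1$-periodic admissible field $v$, which we may assume vanishes near integer times.

The horizontal foliation is unstable for $F$ and the vertical one is stable. Fix a smooth positive function $\varpi$ on $\Omega$ that equals $r$ near $\Sigma$. The two foliations are the kernels of the forms
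\[
\sigma^u=\varpi\,dy,\qquad\sigma^s=\varpi\,dx,
\]
which are defined up to sign. Near $\partial\Omega$,
\[
\sigma^s=\tfrac2p\cos\tfrac{p\theta}2\,dI-2I\sin\tfrac{p\theta}2\,d\theta,\qquad
\sigma^u=\tfrac2p\sin\tfrac{p\theta}2\,dI+2I\cos\tfrac{p\theta}2\,d\theta .
\]
So both forms extend smoothly across $\partial\Omega$. Their zeros are nondegenerate and lie on $\partial\Omega$.

A \emph{copy} of $F$ is a map $X=RFR^{-1}$, where $R$ is an area-preserving diffeomorphism. We transport by $R$ the domain, the flat charts, the weight and the forms, and denote the results by $\Omega_X$, $(x_X,y_X)$, $\varpi_X$ and $\sigma_X^{u},\sigma_X^s$. The formulas above show that:
\begin{equation}\label{eq:charts}
\parbox{0.85\textwidth}{where $\dist(\cdot,\partial\Omega_X)\ge\delta$, the flat distance to $\Sigma$ is at least $c\delta^{1/2}$, and the flat charts and their inverses have first and second derivatives bounded by $C\delta^{-C}$.}
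\end{equation}
For two copies $X,Y$, the \emph{tangency function} $\tau_{X,Y}$ is the ratio of $\sigma^s_X\wedge\sigma^u_Y$ to the area form. Up to sign, it is a smooth function on $\overline\Omega_X\cap\overline\Omega_Y$, and
\begin{equation}\label{eq:tau}
|\tau_{X,Y}|=\varpi_X\varpi_Y\left|\frac{\partial y_Y}{\partial y_X}\right|\quad\text{on }\Omega_X\cap\Omega_Y .
\end{equation}
In particular $\tau_{X,X}=\pm\varpi_X^2$ has finite order, because $\varpi^2=4I/p$ near $\partial\Omega$.

\subsection{Undoing the motion in the holes}

\begin{lemma}\label{lem:G}
There is an area-preserving diffeomorphism $J$, supported near $H$ and preserving $H$, such that the copy $G=J^{-1}FJ$ equals $F^{-1}$ on $H$, and $\tau_{G,F}$, $\tau_{F,G}$ have finite order on $\overline\Omega$.
\end{lemma}

\begin{proof}
We work near one disc, with $r_0$ small. Let $\beta(r)\in[0,\pi/2]$ be smooth, with $\beta=\pi/2$ for $r\le r_0$ and $\beta=0$ for $r\ge2r_0$. Let $Q$ be the map $\vartheta\mapsto\vartheta+\beta(r)$, extended to the disc as the rotation by $\pi/p$. Let $T$ be the time-one map of the Hamiltonian $\chi h^2/2$. Here $\chi$ is a fixed function of $r/r_0$, equal to $1$ on the disc and for $r\le3r_0$, and to $0$ for $r\ge4r_0$. Put $J=T\circ Q$.

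On the disc $T$ commutes with $F$, and $h\circ Q=-h$. Hence $G=F^{-1}$ there. On $\Omega$ we have
\[
\tau_{G,F}=\pm\varpi\,(\varpi\circ J)\,\partial_x(x\circ J),\qquad
\tau_{F,G}=\pm\varpi\,(\varpi\circ J)\,\partial_y(y\circ J).
\]
Outside the support of $J$ both equal $\pm\varpi^2$. For $2r_0\le r\le 4r_0$, the derivative of $J=T$ in flat charts is $\mathrm{Id}+O(r_0^2)$, so neither function vanishes.

For $0<r\le2r_0$, set $(\xi,\zeta)=(r\cos(\vartheta+\beta),r\sin(\vartheta+\beta))$. Then
\[
J(x,y)=(\xi e^{\xi\zeta},\zeta e^{-\xi\zeta}).
\]
For fixed $r$, the functions $\partial_x(x\circ J)$ and $\partial_y(y\circ J)$ are real-analytic in $\vartheta$. Evaluate the first at $\vartheta=\pi/2$ and the second at $\vartheta=0$. In each case the derivative is taken along the circle $r=\mathrm{const}$, so $\beta'$ does not appear. Up to a positive factor, both values are
\[
(1-r^2\sin\beta\cos\beta)\cos\beta+r^2\sin^3\beta>0 .
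\]
Thus both functions have finite order in $\vartheta$.

Finally, for $r\le r_0$ we have $J=(-ye^{-xy},xe^{xy})$. So $|\tau_{G,F}|$ is comparable to $I^2\sin^2(p\theta/2)$, and $|\tau_{F,G}|$ to $I^2\cos^2(p\theta/2)$. Neither is flat at any point of $\{I=0\}$.
\end{proof}

The factor $T$ is essential. Without it, $G$ would equal $F^{-1}$ on a neighbourhood of $H$, and the tangency functions would vanish on an open set.

\subsection{Placing the holes}

\begin{proposition}\label{prop:six}
If $\eps$ is small, there are area-preserving diffeomorphisms $R_1,R_2,R_3$ such that the sets $H_i=R_iH$ satisfy \eqref{eq:holes}, and $\tau_{X,Y}$ has finite order on $\overline\Omega_X\cap\overline\Omega_Y$ for all $X,Y$ among the six maps
\[
F_i=R_iFR_i^{-1},\qquad G_i=R_iGR_i^{-1}.
\]
On the round sphere the $R_i$ can be taken to be rotations.
\end{proposition}

\begin{proof}
Choose an open disc $B$, with closure in $\operatorname{int}M$ and area larger than $3\eps$, that contains $H$ and the support of $J$. By Moser's theorem, compactly supported area-preserving diffeomorphisms of $B$ act transitively on families of disjoint smooth closed discs of prescribed areas. So we can choose $R_i$ supported in $B$ such that all the discs $R_iD_j$ are disjoint, with the single exception
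\[
R_3D_1\subset\operatorname{int}R_2D_2 .
\]
Since $|D_1|=\eps^2$, this gives \eqref{eq:holes}. The configuration persists under small area-preserving perturbations of the $R_i$, and the sets $\partial H_i$ are pairwise disjoint.

If $X$ and $Y$ have the same index, the finite order follows from Lemma~\ref{lem:G}. For different indices we perturb. Let $B'\subset B$ be a compact set containing the supports of $J$ and of the $R_i$ in its interior. Choose finitely many Hamiltonian fields, compactly supported in $B$, whose lifts to the projective tangent bundle span its tangent space at every point over $B'$. Let $\Xi_z$ be the composition of their flows for the times given by the vector $z$, and replace $R_i$ by $\Xi_{z_i}R_i$ with $z_i$ small.

Outside $B$ we still have $\tau_{X,Y}=\pm\varpi^2$. On $\overline B\setminus B'$ the function $\tau_{X,Y}$ is close to $\pm\varpi^2$, hence nonzero. Consider a zero of $\tau_{X,Y}$ in $B'$. If both forms are nonzero there, some variation of the parameters fixes the point and turns one kernel, so the derivative in the parameters is nonzero. If one form vanishes there, the other does not, because the $\partial H_i$ are disjoint. Since the zero of the form is nondegenerate, the spatial gradient of $\tau_{X,Y}$ is then nonzero. By the parametric Sard theorem, for almost all small $(z_1,z_2,z_3)$ the functions $\tau_{X,Y}$ have nonzero gradient at all their zeros in $B'$.

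On the sphere, fix distinct points $c_j$, no two of them antipodal. Choose rotations $R_i$ such that the points $R_ic_j$ are distinct, except for $R_3c_1=R_2c_2$. Take $\eps$ small, and choose the identification with $\Sph$ so that $D_j$ is a round cap centred at $c_j$. This gives the same configuration. Since $SO(3)$ acts transitively on the projective tangent bundle, the perturbation argument applies with rotations $\Xi_z$ and $B'=\Sph$.
\end{proof}

Finite order is an open condition, so the choice just made involves finitely many parameters and requires no fine tuning. From now on the six maps are fixed, and $X,Y$ always denote two of them, possibly equal. We define $v_i$ and $w_i$ as the push-forwards of $v$ by $R_i$ and by $R_iJ^{-1}$.

\section{Averages along curves}\label{sec:curves}

\begin{definition}
An \emph{$\eta$-curve for $X$} is a curve $\gamma\subset\Omega_X$ which, in flat charts continued along it, is a $C^1$ graph $x=c(y)$ over an interval of length at least $\eta$, has slope $|c'|\le1/\eta$, and stays at flat distance at least $\eta$ from $\Sigma$. For any graph $\gamma$ over the $y$-axis, $\av f\gamma$ denotes the mean of $f$ on $\gamma$ with respect to $dy$.
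\end{definition}

Throughout, $\eta$ and $\delta$ are sufficiently small.

\subsection{Equidistribution}

\begin{lemma}\label{lem:equi}
There is $\alpha>0$ such that, for every $\eta$-curve $\gamma$ for $X$, every Lipschitz $f$ on $M$ and every $n\ge0$,
\[
|\av{f\circ X^{-n}}\gamma-\av f{\Omega_X}|\le C\eta^{-C}e^{-\alpha n}\|f\|_\Lip .
\]
The same holds with $X^n$ in place of $X^{-n}$ if the roles of $x$ and $y$ are exchanged.
\end{lemma}

\begin{proof}
Assume first that $f$ has Lipschitz norm one in the flat metric. By subdividing, we may assume that the $y$-length of $\gamma$ lies in $[\eta^3,2\eta^3]$. Then $\gamma$ and its $\eta^2$-neighbourhood lie in one flat chart. Consider the probability density
\[
g(x,y)=\chi_1(y)\,\chi_2(x-c(y)).
\]
Here $\chi_2$ is a bump supported in $[-\eta^2,\eta^2]$, and $\chi_1$ is supported in the $y$-interval and within $\mu$ of its normalized indicator in $L^1$. We can arrange that $g$ has flat Lipschitz norm at most $C\eta^{-C}\mu^{-1}$. As $X^{-n}$ contracts horizontal segments by $\Lambda^{-n}$,
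\[
\av{f\circ X^{-n}}\gamma=\int g\,(f\circ X^{-n})+O(\mu+\Lambda^{-n}).
\]
Proposition~\ref{prop:pA}(d), with $\mu=e^{-cn/2}$, gives the claim.

If $\|f\|_\Lip=1$ on $M$, let $\chi$ be a cutoff which vanishes within flat distance $\mu$ of $\Sigma$ and equals one beyond distance $2\mu$. Both $f\chi$ and $1-\chi$ have flat Lipschitz norm at most $C\mu^{-C}$. Moreover $|f-f\chi|\le1-\chi$ and $\int(1-\chi)\le C\mu^2$. The first case bounds the error by $C\mu^2+C(\eta\mu)^{-C}e^{-cn}$, and we take $\mu=e^{-c'n}$ with $c'$ small. The last assertion is symmetric.
\end{proof}

\subsection{Switching between two maps}
Let $\Gamma=\partial M\cup\partial H_1\cup\partial H_2\cup\partial H_3$. We call the components of $M\setminus\Gamma$ \emph{cells}. Define the bad set
\[
\cB(\delta)=\{\dist(\cdot,\Gamma)\le\delta\}\cup\bigcup_{X,Y}\{|\tau_{X,Y}|\le\delta\}.
\]
Its $\delta$-neighbourhood lies in $\cB(C\delta)$. By Proposition~\ref{prop:six} and \eqref{eq:sublevel},
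\begin{equation}\label{eq:bad}
|\cB(\delta)|\le C\delta^c .
\end{equation}

\begin{lemma}\label{lem:change}
The following holds for every sufficiently large $q$. Let $\gamma$ be a graph $x=c(y)$ for $X$, over an interval of length in $[\delta^q,2\delta^q]$, with $|c'|\le\delta^q$. Suppose that $\gamma$ contains a point $z\notin\cB(\delta)$. Then $\gamma$ lies within distance $\delta/2$ of $z$, hence in one cell. If $z\in\Omega_Y$, then $\gamma$ is a $\delta^{2q}$-curve for $Y$, and the means of a bounded function $f$ on $\gamma$ with respect to $dy_X$ and $dy_Y$ differ by at most $C\delta\|f\|_\infty$.
\end{lemma}

\begin{proof}
On the ball of radius $\delta/2$ about $z$ we may use \eqref{eq:charts}, whose constants do not depend on $q$. This gives the first claim. It also gives, along $\gamma$,
\[
\frac{dy_Y}{dy_X}=\frac{\partial y_Y}{\partial y_X}(z)+O(\delta^{q-C}),\qquad \left|\frac{dx_Y}{dy_X}\right|\le C\delta^{-C}.
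\]
By \eqref{eq:tau}, the constant term has modulus at least $c\delta$. So $dy_Y/dy_X$ is constant up to a relative error $O(\delta)$. In the charts of $Y$, the curve is therefore a graph with slope at most $C\delta^{-C-1}$ over an interval of length at least $c\delta^{q+1}$.
\end{proof}

We fix such a $q$. A function $f$ with $|f|\le1$ is called \emph{$(\delta,e)$-balanced for $Y$, with value $a\in[-1,1]$}, if
\[
|\av f\gamma-a|\le e\qquad\text{for every $\delta^{2q}$-curve $\gamma$ for $Y$}.
\]
The next lemma says that a balanced function cannot be unmixed by any power of any of the six maps.

\begin{lemma}\label{lem:noecho}
Let $f$ be $(\delta,e)$-balanced for $Y$ with value $a$, and let $P\subset\Omega_X\cap\Omega_Y$ be a cell. For all $m\ge0$ and all Lipschitz $\psi$,
\[
\left|\int_P(f-a)\,(\psi\circ X^m)\right|\le C(e+\delta^c)\|\psi\|_\Lip .
\]
\end{lemma}

\begin{proof}
For almost every $z\in\Omega_X$, let $\gamma_z$ be the vertical segment for $X$ of length $\delta^q$ centred at $z$. Vertical translation preserves area on the double cover where the foliation is oriented. Hence $\int_{\Omega_X}g=\int_{\Omega_X}\av g{\gamma_z}\,dz$ for bounded $g$. We apply this to $g=\one_P(f-a)(\psi\circ X^m)$.

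By \eqref{eq:bad}, we may discard the points of $\cB(\delta)\cup X^{-m}\cB(\delta)$. For any other $z$, Lemma~\ref{lem:change} shows that $\gamma_z$ is either disjoint from $P$ or contained in it. In the second case $|\av f{\gamma_z}-a|\le e+C\delta$. The curve $X^m\gamma_z$ is a vertical segment of length at most $\delta^q$, centred outside $\cB(\delta)$. So $\psi\circ X^m$ varies by at most $\delta\|\psi\|_\Lip$ on $\gamma_z$, and $|\av g{\gamma_z}|\le C(e+\delta)\|\psi\|_\Lip$.
\end{proof}

\begin{lemma}\label{lem:transfer}
There is $C_1$ with the following property. Suppose that $\Omega_X=\Omega_Y$, that $f$ is $(\delta,e)$-balanced for $Y$, and that $n\ge C_1\log(1/\delta)$. Then $f\circ X^{-n}$ is $(\delta,e+C\delta^c)$-balanced for $X$, with the same value.
\end{lemma}

\begin{proof}
Let $\gamma$ be a $\delta^{2q}$-curve for $X$, and let $a$ be the value of $f$. If $C_1$ is large, $X^{-n}\gamma$ is a graph with slope at most $\Lambda^{-2n}\delta^{-2q}\le\delta^q$ over an interval longer than $\delta^q$. Also $\av{f\circ X^{-n}}\gamma=\av f{X^{-n}\gamma}$. Cut $X^{-n}\gamma$ into pieces of equal $y$-length in $[\delta^q,2\delta^q]$. By Lemma~\ref{lem:change}, the mean of $f$ is within $e+C\delta$ of $a$ on every piece not contained in $\cB(\delta)$.

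Let $\chi$ satisfy $\one_{\cB(\delta)}\le\chi\le\one_{\cB(C\delta)}$ and $\|\chi\|_\Lip\le C/\delta$. By Lemma~\ref{lem:equi} and \eqref{eq:bad}, the proportion of the remaining pieces is at most
\[
\av{\chi\circ X^{-n}}\gamma\le C\delta^c+C\delta^{-C}e^{-\alpha n}\le C\delta^c. \qedhere
\]
\end{proof}

\subsection{The motion in the holes}
During a stage the holes do move, but they produce only polynomial stretching.

\begin{lemma}\label{lem:hole}
For every Lipschitz $\psi$, every $m\ge0$ and every small $\mu>0$, there is a function $\widetilde\psi$ on $M$ with
\[
\|\one_{H_i}\,(\psi\circ F_i^m)-\widetilde\psi\|_{L^1}\le C\mu^c\|\psi\|_\infty,\qquad
\|\widetilde\psi\|_\Lip\le C(1+m)\mu^{-C}\|\psi\|_\Lip .
\]
\end{lemma}

\begin{proof}
It suffices to treat $F$ on one disc. There $h$ has finitely many critical points. All are nondegenerate, except possibly the centre, where $|\nabla h|=p\varrho^{p-1}$. Let $Z_\mu$ be the set where $h$ is within $\mu$ of a critical value. This set is invariant under the flow of $h$, and it contains a neighbourhood of the boundary circle. By \eqref{eq:sublevel} its area is at most $C\mu^c$. Outside it, $|\nabla h|\ge c\mu^C$.

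Let $V$ be the Hamiltonian field of $h$ and let $W=\nabla h/|\nabla h|^2$. Since $[V,W]h=0$, we have $[V,W]=\omega V$ with $|\omega|\le C|\nabla h|^{-3}$. Outside $Z_\mu$, the differential of the time-$t$ flow therefore sends $V$ to $V$, and $W$ to $W+O(t\mu^{-C})V$. Hence $|DF^m|\le C(1+m)\mu^{-C}$ there. Take $\widetilde\psi=\chi(h)\,(\psi\circ F^m)$, extended by zero, where $\chi(h)$ vanishes on $Z_\mu$ and equals one outside $Z_{2\mu}$.
\end{proof}

\section{Exponential mixing}\label{sec:mix}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $e^L$ bound the Lipschitz constants of the six maps and their inverses. Put $K_0=\max\{2,8L/\alpha\}$, and let $K\ge K_0$. We first take a mean-free $f$ with $\|f\|_\Lip\le1$, and set $\rho(t)=f\circ\phi_t^{-1}$. Define
\[
a_k=\av{\rho(t_{k-1})}{\Omega_k},\qquad \delta_k=e^{-bK^k},
\]
where $b>0$ is a small constant. We only need to consider large $k$.

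\smallskip\noindent\emph{Step 1: each stage balances the scalar outside its holes.}
Since $t_{k-1}\le4K^{k-1}$, we have $\|\rho(t_{k-1})\|_\Lip\le e^{4LK^{k-1}}\le e^{\alpha K^k/2}$. Apply Lemma~\ref{lem:equi} with $n=K^k$ and $\eta=\delta_k^{2q}$, and then Lemma~\ref{lem:transfer}. If $b$ is small, we find that
\begin{equation}\label{eq:balanced}
\begin{aligned}
&\rho(t_{k-1}+K^k)\text{ is $(\delta_k,C\delta_k)$-balanced for $F_k$, with value $a_k$},\\
&\rho(t_k)\text{ is $(\delta_k,C\delta_k^c)$-balanced for $G_k$, with value $a_k$}.
\end{aligned}
\end{equation}

For a cell $P$, let $l=l(P,k)$ be the largest index $l\le k$ such that $P\subset\Omega_l$. No point lies in all three $H_i$, so $l\ge k-2$. The $j$-th stage fixes $H_j$ pointwise, and therefore $\rho(t_k)=\rho(t_l)$ on $P$. Lemma~\ref{lem:noecho} with $Y=G_l$ now gives
\begin{equation}\label{eq:cell}
\left|\int_P\big(\rho(t_k)-a_{l(P,k)}\big)\,(\psi\circ X^m)\right|\le C\delta_{k-2}^c\|\psi\|_\Lip
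\end{equation}
for all $m\ge0$ and every $X$ with $P\subset\Omega_X$. Taking $X=G_l$, we see that the case $m=0$ is available for every cell.

\smallskip\noindent\emph{Step 2: the values $a_k$ are exponentially small.}
This is the quantitative form of \eqref{eq:nil}. We use \eqref{eq:cell} with $\psi=1$. Let $k\equiv2$ modulo $3$, and let $\approx$ denote equality up to $O(\delta_{k-2}^c)$.

We have $l(P,k)=k$ on $\Omega_2$, and $l(P,k)=k-1$ on $H_2\subset\Omega_1$. Since $\rho$ is mean-free,
\[
(1-\eps)a_k+\eps a_{k-1}\approx0 .
\]
By \eqref{eq:holes}, $|\Omega_3\cap H_2|=\eps-\eps^2=\eps|\Omega_3|$. Hence
\[
a_{k+1}=\av{\rho(t_k)}{\Omega_3}\approx(1-\eps)a_k+\eps a_{k-1}\approx0 .
\]
Using $H_1\subset\Omega_3$ and then $H_2\subset\Omega_1$, we get
\[
(1-\eps)a_{k+2}=-\int_{H_1}\rho(t_{k+1})\approx-\eps a_{k+1}\approx0,\qquad
(1-\eps)a_{k+3}=-\int_{H_2}\rho(t_{k+2})\approx-\eps a_{k+2}\approx0 .
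\]
Thus $|a_j|\le C\delta_{j-5}^c$ for all large $j$. Allowing $c$ to depend on $K$, we deduce from \eqref{eq:cell} that
\begin{equation}\label{eq:cell2}
\left|\int_P\rho(t_k)\,(\psi\circ X^m)\right|\le Ce^{-cK^k}\|\psi\|_\Lip\qquad(P\subset\Omega_X,\ m\ge0)
\end{equation}
for every large $k$.

\smallskip\noindent\emph{Step 3: times inside a stage.}
Let $t\in[t_k,t_{k+1}]$ be an integer, and put $n=K^{k+1}$. If $t=t_k+m$ with $m\le n$, then
\[
\int_{\Omega_{k+1}}\rho(t)\psi=\int_{\Omega_{k+1}}\rho(t_k)\,(\psi\circ F_{k+1}^m),
\]
which is bounded by \eqref{eq:cell2}. If $t=t_k+n+m$, we use instead the first line of \eqref{eq:balanced}, Lemma~\ref{lem:noecho} with $Y=F_{k+1}$ and $X=G_{k+1}$, and the bound on $a_{k+1}$. In both cases the integral over $\Omega_{k+1}$ is at most $Ce^{-cK^k}\|\psi\|_\Lip$ in modulus.

On $H_{k+1}$ the flow from time $t_k$ to time $t$ is $F_{k+1}^{m'}$, where $m'=m$ or $m'=n-m$. By Lemma~\ref{lem:hole} and the case $m=0$ of \eqref{eq:cell2},
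\[
\left|\int_{H_{k+1}}\rho(t)\psi\right|
=\left|\int_{H_{k+1}}\rho(t_k)\,(\psi\circ F_{k+1}^{m'})\right|
\le C\big(\mu^c+n\mu^{-C}e^{-cK^k}\big)\|\psi\|_\Lip .
\]
Take $\mu=e^{-c'K^k}$ with $c'$ small. Since $t\le4K^{k+1}$, there is $\lambda>0$ such that
\begin{equation}\label{eq:lip}
\left|\int_Mf\,(\psi\circ\phi_t)\right|=\left|\int_M\rho(t)\psi\right|\le Ce^{-\lambda t}\|f\|_\Lip\|\psi\|_\Lip .
\end{equation}
This extends to real $t$, because the flow over a time interval of length at most one is uniformly Lipschitz.

\smallskip\noindent\emph{Step 4: Sobolev observables.}
We may assume $s\le1$. Mollifying at scale $\mu$ and correcting the mean, we approximate $f\in H^s$ by a function $f_\mu$ with the same mean such that
\[
\|f-f_\mu\|_{L^2}\le C\mu^s\|f\|_{H^s},\qquad \|f_\mu\|_\Lip\le C\mu^{-2}\|f\|_{H^s}.
\]
We do the same for $\psi$. By \eqref{eq:lip}, the left side of \eqref{eq:main} is at most $C(\mu^s+\mu^{-4}e^{-\lambda t})\|f\|_{H^s}\|\psi\|_{H^s}$. The choice $\mu=e^{-\lambda t/5}$ finishes the proof.
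\end{proof}

\section{Dissipation in logarithmic time}\label{sec:diss}

Let $X$ be one of the six maps, with domain $\Omega$ and holes $H$. Let $\sS$ be the solution operator of \eqref{eq:AD} over one period of the corresponding field. It preserves positivity, constants and integrals, and it contracts every $L^p$. Its adjoint $\sS^*$ is the same operator for the reversed field, whose time-one map is $X^{-1}$. We may assume that $\kappa$ is small.

We use the standard bounds
\begin{equation}\label{eq:basic}
\kappa\|\nabla\sS f\|_{L^2}^2\le C\|f\|_{L^2}^2,\qquad
\|\sS^mf-f\circ X^{-m}\|_{L^2}\le C^m\sqrt\kappa\,\|\nabla f\|_{L^2}.
\end{equation}
The first follows from the energy identity and the inequality $\frac d{dt}\|\nabla\rho\|_{L^2}^2\le C\|\nabla\rho\|_{L^2}^2$. The second follows from $\frac d{dt}\|\rho-\rho^0\|_{L^2}^2\le\frac\kappa2\|\nabla\rho^0\|_{L^2}^2$, where $\rho^0$ is the inviscid solution.

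Applying the second bound to $\one_H$ smoothed at scale $\kappa^{1/3}$, we get $\|\sS^n\one_H-\one_H\|_{L^1}\le Cn\kappa^{1/3}$. By positivity, little mass crosses the edge of the holes:
\begin{equation}\label{eq:leak}
\|\one_\Omega\,\sS^n(\one_Hf)\|_{L^1}+\|\one_H\,\sS^n(\one_\Omega f)\|_{L^1}\le Cn\kappa^{1/3}\|f\|_\infty .
\end{equation}

\subsection{Smoothing along the leaves}
Let $\delta\ge\kappa^{1/3}$ be small and put $\ell=\delta^{q'}$, where $q'$ is a large constant. Let $\cA^u$ and $\cA^s$ denote averaging over the centred horizontal and vertical flat segments of length $2\ell$. Both are self-adjoint contractions of $L^2(\Omega)$. Put $N=1+\lceil|\log\kappa|/\log\Lambda\rceil$.

\begin{lemma}\label{lem:smooth}
If $|f|\le1$ and $n\ge N$, then
\[
\|(1-\cA^u)\sS^nf\|^2_{L^2(\Omega)}+\|(1-\cA^s)\sS^{*n}f\|^2_{L^2(\Omega)}\le CN\delta .
\]
\end{lemma}

\begin{proof}
We treat the first term; the second is symmetric. For $0<w\le\ell$, let $\Theta_{\pm w}$ be the two horizontal translations by $w$. Their labelling is local, but sums over both signs are globally defined. Set
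\[
D(f,w)=\sum_\pm\int_\Omega|f\circ\Theta_{\pm w}-f|^2 .
\]
We claim that, for $|f|\le1$,
\begin{equation}\label{eq:rec}
D(\sS f,w)\le D(f,w/\Lambda)+C\delta .
\end{equation}

Let $g(t)$, $0\le t\le1$, be the solution with datum $f$, composed with the inviscid flow. It solves $\partial_tg=\kappa\operatorname{div}(\mathsf a\nabla g)$, where $\mathsf a$ is smooth, uniformly elliptic and independent of $\kappa$. Since $g(1)=(\sS f)\circ X$, we have $D(\sS f,w)=D(g(1),w/\Lambda)$.

Let $\chi$ be a cutoff supported in $\Omega$, which vanishes within distance $\delta$ of $\partial\Omega$, equals one beyond distance $2\delta$, and satisfies $|\nabla\chi|\le C/\delta$. By \eqref{eq:charts}, on the support of $\chi$ the map $\Theta=\Theta_{\pm w/\Lambda}$ is $\delta$-close to the identity in $C^1$, provided $q'$ is large. It also preserves area. So $g\circ\Theta$ solves there the same equation with a coefficient $\widetilde{\mathsf a}$ such that $|\widetilde{\mathsf a}-\mathsf a|\le C\delta$. The difference $e=g\circ\Theta-g$ satisfies $|e|\le2$ and
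\[
\partial_te=\kappa\operatorname{div}(\mathsf a\nabla e)+\kappa\operatorname{div}\big((\widetilde{\mathsf a}-\mathsf a)\nabla(g\circ\Theta)\big).
\]
Multiply by $\chi^2e$, sum over the signs and integrate. Young's inequality gives
\[
\frac d{dt}\sum_\pm\int\chi^2e^2\le C\kappa\delta^{-2}+C\delta^2\kappa\|\nabla g\|_{L^2}^2 .
\]
Here $\kappa\delta^{-2}\le\delta$, and $\kappa\int_0^1\|\nabla g\|_{L^2}^2\,dt\le C$ by the energy identity. Removing $\chi$ costs $C\delta$. This proves \eqref{eq:rec}.

Next, \eqref{eq:charts} and \eqref{eq:basic} give $D(\sS f,w)\le C\delta+C\delta^{-C}w^2/\kappa$. This is at most $C\delta$ when $w\le\kappa\ell$. Using \eqref{eq:rec} for the last $N-1$ periods, we obtain $D(\sS^nf,w)\le CN\delta$ for all $w\le\ell$. The lemma follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Dissipation outside the holes}

\begin{proposition}\label{prop:diss}
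There is $C_2$ such that the following holds. If $f$ is bounded, mean-free and vanishes on $H$, then
\[
\|\sS^nf\|_{L^2}\le C\kappa^c\|f\|_\infty\qquad\text{for all }n\ge C_2|\log\kappa| .
\]
\end{proposition}

\begin{proof}
Let $\delta=\kappa^\nu$ and $m=\lceil C_3\log(1/\delta)\rceil$. We choose $C_3$ large, and then $\nu$ small. Let $|f|,|g|\le1$, and put $f'=\sS^Nf$ and $g'=\sS^{*N}g$. We write $\approx$ for equality up to $O(\kappa^c)$. By \eqref{eq:leak} and Lemma~\ref{lem:smooth},
\[
\int_M(\sS^{2N+m}f)\,g\approx\int_\Omega(\sS^mf')\,g'\approx\int_\Omega(\cA^u\sS^mf')\,(\cA^sg')\approx\int_M(\sS^mf')\,\psi,
\qquad\psi=\chi\,\cA^u\cA^sg',
\]
with $\chi$ as in the previous proof. On the support of $\chi$, the operator $\cA^u\cA^s$ averages over a flat square of side $2\ell$. Hence $|\psi|\le1$ and $\|\psi\|_\Lip\le C\delta^{-C}$.

If $\nu$ is small, \eqref{eq:basic} lets us replace $\sS^{*m}\psi$ by $\psi\circ X^m$. Using Lemma~\ref{lem:smooth} once more,
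\[
\int_M(\sS^mf')\,\psi\approx\int_\Omega f'\,(\psi\circ X^m)\approx\int_\Omega f'\,\cA^u(\psi\circ X^m).
\]
If $C_3$ is large, the horizontal version of Lemma~\ref{lem:equi} shows that $\cA^u(\psi\circ X^m)=\av\psi\Omega+O(\delta)$ at all points at distance at least $\delta$ from $\partial\Omega$. By \eqref{eq:leak}, $\int_\Omega f'\approx\int_Mf'=0$. Therefore $\int_M(\sS^{2N+m}f)\,g\approx0$. Taking $g=\sS^{2N+m}f$ proves the claim for $n=2N+m$, and hence for all larger $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diss}]
Let $\rho_0$ be mean-free with $|\rho_0|\le1$. Now $\approx$ denotes equality up to $O(\kappa^c)$ in $L^1$. Let $k$ be the least index with $k\equiv1$ modulo $3$ and $K^k\ge C_2|\log\kappa|$. Then $t_{k+3}\le C|\log\kappa|$.

Consider a stage $j\in\{k,\dots,k+3\}$. With $a=\av{\rho(t_{j-1})}{\Omega_j}$, write
\[
\rho(t_{j-1})=\one_{\Omega_j}\big(\rho(t_{j-1})-a\big)+a\one_{\Omega_j}+\one_{H_j}\rho(t_{j-1}).
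\]
By Proposition~\ref{prop:diss} and \eqref{eq:leak}, $\rho(t_j)\approx a$ on $\Omega_j$. Moreover, if $\rho(t_{j-1})\approx b$ on $H_j$ for a constant $b$, then also $\rho(t_j)\approx b$ on $H_j$.

We now follow \eqref{eq:nil}. After stage $k$ we have $\rho\approx b$ on $\Omega_1\supset H_2$, for some constant $b$. After stage $k+1$ we have $\rho\approx a\one_{\Omega_2}+b\one_{H_2}$, with $(1-\eps)a+\eps b\approx0$. By \eqref{eq:holes}, the mean of this function over $\Omega_3$ is also $(1-\eps)a+\eps b$. So after stage $k+2$ we have $\rho\approx0$ on $\Omega_3\supset H_1$. The mean of $\rho$ over $\Omega_1$ is then $O(\kappa^c)$, and after stage $k+3$ we have $\rho\approx0$ on $M$.

Since $|\rho|\le1$, it follows that $\|\rho(t)\|_{L^2}\le C\kappa^c$ for all $t\ge t_{k+3}$. This is the case $p=\infty$. For $2<p<\infty$, apply the Riesz--Thorin theorem to the solution operator composed with the projection onto mean-free functions, which is a contraction of $L^2$.
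\end{proof}

\end{document}
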